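\documentclass[12pt, a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\Spec}{{\rm Spec \,}}

\begin{document}

\title{Retract rationality of $\A^1$-connected cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth cubic hypersurface over an arbitrary field is retract rational if and only if it is $\A^1$-connected, which answers a question of Asok and Morel for these varieties. In characteristic $0$, the same holds for every smooth proper variety that is stably birational to a cubic hypersurface with arbitrary singularities. We deduce that retract rationality specializes in smooth families of cubic hypersurfaces, also in mixed characteristic.
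\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field. The $\A^1$-homotopy theory of Morel and Voevodsky \cite{MV} attaches to a smooth variety $X$ over $k$ a Nisnevich sheaf $\pi_0^{\A^1}(X)$, and $X$ is called \emph{$\A^1$-connected} when this sheaf is a point. For proper $X$, Asok and Morel \cite{AM} translated this condition into one about chains of rational curves over extensions of $k$. This places it among the classical weakenings of rationality. Recall that $X$ is \emph{retract rational}, in the sense of Saltman \cite{Saltman}, if a dense open subset of $X$ is a retract of an open subset of an affine space. For smooth proper varieties, one has
\[
\begin{split}
\text{stably rational} &\Longrightarrow \text{retract rational} \Longrightarrow \A^1\text{-connected}\\
&\Longrightarrow \text{universally } {\rm CH}_0\text{-trivial};
\end{split}
\]
see \cite{AM} and \cite{KS}. The first and the last implications are strict, even among rationally connected complex varieties, by recent work of Gong, Liang and Xu \cite{GLX} and of Fiammengo and L\"uders \cite{FL}, respectively. The question whether the middle implication can be reversed was raised in \cite[Remark 2.3.11]{AM} and is recorded as open in \cite[Remark 2.4]{Sawant}. The difficulty is that $\A^1$-connectedness supplies rational curves defined over the function field of $X$, whereas a retraction has to be defined on a variety that is rational over $k$.

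The corresponding question has a positive answer for several classes of algebraic groups. For tori, this comes from the work of Colliot-Th\'el\`ene and Sansuc \cite{CTS} and of Saltman \cite{Saltman}. Gille \cite{Gille} treated isotropic, simply connected, absolutely almost simple groups, and Sawant \cite{Sawant} has recently treated all semisimple, simply connected groups. These proofs depend on flasque resolutions, unipotent subgroups and the patching of torsors.

This paper is concerned with cubic hypersurfaces, where none of those tools is available. The above properties are delicate for cubics. For instance, some smooth complex cubic threefolds are universally ${\rm CH}_0$-trivial \cite{Voisin}, \cite{CT}, while a very general one is not \cite{EGFS}. We answer the question of Asok and Morel for all smooth cubics.

\begin{introthm}[Theorem \ref{theorem smooth}]
\label{intro 1}
For a smooth cubic hypersurface $X$ of dimension at least $2$ over an arbitrary field $k$, the following are equivalent:
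\begin{itemize}
\item[(1)] $X$ is $\A^1$-connected;
\item[(2)] $X$ is retract rational;
\item[(3)] some morphism from an open subset of an affine space over $k$ to $X$ is surjective on $F$-points for every infinite field $F \supset k$.
\end{itemize}
\end{introthm}

We obtain Theorem \ref{intro 1} from a relative statement (Theorem \ref{theorem relative}), which applies to cubics that need not be $\A^1$-connected. It implies that if two smooth cubics with rational points are $\A^1$-weakly equivalent, then each is a rational retract of the product of the other with an affine space (Corollary \ref{corollary weak equivalence}). In characteristic $0$, we also extend the implication $(1) \Rightarrow (2)$ to every smooth proper variety that is stably birational to a possibly singular cubic (Theorem \ref{theorem singular}). We do not settle the question for general smooth proper varieties.

The proof rests on Proposition \ref{proposition key}. Projection from a rational point exhibits $k(X)$ as a quadratic extension of a rational function field. Given a rational curve on $X$ over $k(X)$, we join its points to those of the conjugate curve and take third intersection points with $X$. The resulting map descends to a variety that is rational over $k$. Over $k(X)$ itself, the parameters on the two curves are independent, so we can travel along the first curve while standing still on the second. In this way, one endpoint of the curve is expressed in terms of the other by a formula defined over $k$. Taking the third intersection of conjugate points is a classical device \cite{Manin}. Koll\'ar \cite{Kollar-cubic} applied it to a Weil restriction in order to prove unirationality, and Swinnerton-Dyer \cite{SD} used quadratic extensions in a similar spirit for weak approximation. What we add is its application to a homotopy of the generic point.

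Rationality and stable rationality specialize in smooth proper families in characteristic $0$, by Kontsevich and Tschinkel \cite{KT} and by Nicaise and Shinder \cite{NS}. We know of no such general theorem for retract rationality. For cubics, Theorem \ref{intro 1} provides one, in all characteristics.

\begin{introthm}[Theorem \ref{theorem specialization}]
\label{intro 2}
Let $\sX$ be a smooth cubic hypersurface of relative dimension at least $2$ over a discrete valuation ring. If the generic fiber of $\sX$ is retract rational, then so is its special fiber.
\end{introthm}

It follows that the geometrically retract rational members of a smooth family of cubics are parametrized by a countable union of closed subsets of the base (Corollary \ref{corollary locus}).

The paper is arranged as follows. Section \ref{section preliminaries} collects the facts about $R$-equivalence and rational retracts that we need. Section \ref{section cubics} deals with the composition law on a cubic hypersurface. In Section \ref{section retractions}, we turn chains of rational curves into retractions. Theorems \ref{intro 1} and \ref{intro 2} and the extension to singular cubics are proved in Section \ref{section characterization}.

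\section{Preliminaries on \texorpdfstring{$R$}{R}-equivalence and rational retracts}
\label{section preliminaries}

This section fixes our terminology and states the known results to be used later. A \emph{variety} over $k$ is a geometrically integral, separated $k$-scheme of finite type. We regard the generic point of a variety $X$ as an element $\eta_X$ of $X(k(X))$.

\begin{definition}
Let $X$ be a variety over $k$ and let $F/k$ be a field extension. Points $x_0, x_1 \in X(F)$ are \emph{directly $R$-equivalent} if there is a rational map $h: \A^1_F \dashrightarrow X_F$, defined at $0$ and $1$, with $h(0) = x_0$ and $h(1)=x_1$. The equivalence relation so generated is \emph{$R$-equivalence}, and its set of classes is written $X(F)/R$.
\end{definition}

Morphisms preserve direct $R$-equivalence. Any two $F$-points of an open subset of an affine space are directly $R$-equivalent, by means of a line through them.

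For a finitely generated separable extension $F/k$, the value of a Nisnevich sheaf on $F$ is the colimit of its values on the dense open subsets of a smooth model of $F$. This is a stalk, so an epimorphism of sheaves is surjective on $F$-points. In particular, this applies to the epimorphism $Y \to \pi_0^{\A^1}(Y)$ for a smooth scheme $Y$ \cite[\S 2, Corollary 3.22]{MV}.

\begin{theorem}[{\cite[Theorem 2.4.3, Corollary 2.4.4]{AM}}]
\label{theorem AM}
Let $X$ be a smooth proper variety over $k$. For every finitely generated separable extension $F/k$, the natural map $X(F)/R \to \pi_0^{\A^1}(X)(F)$ is bijective. Moreover, $X$ is $\A^1$-connected if and only if $X(F)/R$ is a singleton for every such $F$.
\end{theorem}

The second assertion uses Gabber's presentation lemma, which is available over finite fields by \cite{HK}. We will also need the specialization of $R$-equivalence; see \cite{Kollar-specialization}, or \cite[Lemma 2.8]{FL} for the following formulation.

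\begin{proposition}
\label{proposition specialization R}
Let $A$ be a discrete valuation ring with fraction field $L$ and residue field $\kappa$, and let $\sZ$ be a proper $A$-scheme. Reduction of points induces a map $\sZ(L)/R \to \sZ(\kappa)/R$. This map is surjective if $A$ is henselian and $\sZ$ is smooth over $A$.
\end{proposition}

\begin{definition}
A variety $X$ is a \emph{rational retract} of a variety $Z$ if there are nonempty open subsets $U \subset X$ and $V \subset Z$ and morphisms $U \to V \to U$ whose composite is the identity. We call $X$ \emph{retract rational} if it is a rational retract of some $\A^N_k$.
\end{definition}

\begin{lemma}
\label{lemma retract}
Let $X$ and $Z$ be varieties over $k$. Suppose that there are an open subset $W \subset Z$, a $k$-morphism $s: W \to X$ and a point $w \in W(k(X))$ with $s(w) = \eta_X$. Then $X$ is a rational retract of $Z$.
\end{lemma}
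\begin{proof}
Extend $w$ to a morphism $i: U \to W$ on a dense open subset $U$ of $X$. The composite $s \circ i$ agrees with the inclusion $U \subset X$ at the generic point, and hence everywhere. Now take $V = s^{-1}(U)$.
\end{proof}

\section{Cubic hypersurfaces and their composition law}
\label{section cubics}

We review the composition law on a cubic hypersurface (see \cite{Manin}), paying attention to its domain of definition. Throughout this section, $X$ satisfies the following hypothesis, and $X^0$ denotes its smooth locus.

\begin{hypothesis}
\label{hypothesis}
$X \subset \P^{n+1}_k$ is a geometrically integral cubic hypersurface of dimension $n \geq 2$, and either $X$ is smooth or $k$ has characteristic $0$.
\end{hypothesis}

\begin{theorem}[{Koll\'ar \cite{Kollar-cubic}}]
\label{theorem Kollar}
If $X$ is not a cone and $X^0(k)$ is nonempty, then $X$ is unirational over $k$.
\end{theorem}

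Let $C$ be a cubic form defining $X$ and put $C_1(x,y) = \sum_i y_i \, \partial_i C(x)$. For vectors $x$, $y$ with $C(x)=C(y)=0$, we have
\[
C(\lambda x + \mu y) = \lambda\mu \, \bigl(\lambda \, C_1(x,y) + \mu \, C_1(y,x)\bigr).
\]
Let $\Omega \subset X \times X$ be the open subset on which $C_1(x,y) \, C_1(y,x) \neq 0$. It misses the diagonal, because $C_1(x,x) = 3C(x)$. Thus $\Omega$ consists of the pairs of distinct points that span a line meeting $X$ transversally in three points. These three points are necessarily smooth on $X$. The third one is given by the morphism
\[
\Omega \to X^0, \qquad (x,y) \mapsto x * y := \bigl[C_1(y,x)\, x - C_1(x,y)\, y\bigr].
\]
We say that $x*y$ is \emph{defined} only when $(x,y)$ lies in $\Omega$. In that case, all the products below are defined, and
\begin{equation}
\label{equation law}
x*y = y*x, \qquad (x*y)*y = x, \qquad x*(x*y) = y.
\end{equation}

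\begin{lemma}
\label{lemma general position}
Let $F/k$ be a field extension and let $x \in X^0(F)$.
\begin{itemize}
\item[(a)] The open subset $\Omega_x = \{y \mid (x,y) \in \Omega\}$ of $X_F$ is dense, and $y \mapsto x*y$ is an automorphism of $\Omega_x$.
\item[(b)] The function field $F(X)$ is a separable quadratic extension of a purely transcendental extension of $F$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose coordinates over $F$ such that $x = [1:0:\cdots:0]$. Then
\[
C = z_0^2 \, \ell + z_0 \, q + c,
\]
where $\ell$, $q$ and $c$ are forms in $z_1, \ldots, z_{n+1}$. We have $C_1(x,z) = \ell$, which is nonzero because $x$ is smooth, and $C_1(z,x) = \partial_0 C = 2z_0 \ell + q$.

We claim that $\partial_0 C \neq 0$. This is clear unless the characteristic is $2$, in which case $X$ is smooth by Hypothesis \ref{hypothesis}. The $n+1$ forms $\partial_1 C, \ldots, \partial_{n+1} C$ have a common zero in $\P^{n+1}$ over an algebraic closure of $F$. If $\partial_0 C$ were zero, this point would lie on $X$ by Euler's formula and would be singular. The claim follows.

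A nonzero form of degree at most $2$ does not vanish identically on the integral cubic $X_F$, so $\Omega_x$ is dense. By \eqref{equation law}, the map $y \mapsto x*y$ is an involution of $\Omega_x$. This proves (a).

For (b), set $z_1 = 1$. The field $F(X)$ is obtained from $F(z_2, \ldots, z_{n+1})$ by adjoining a root $z_0$ of the quadratic polynomial $C$. This polynomial is irreducible by Gauss's lemma, and it is separable since $\partial_0 C \neq 0$.
\end{proof}

The composition law allows us to enlarge the image of a retraction to the whole smooth locus.

\begin{lemma}
\label{lemma surjective}
If $X$ is retract rational, then there are an open subset $W$ of an affine space over $k$ and a morphism $W \to X^0$ that is surjective on $F$-points for every infinite field $F \supset k$.
\end{lemma}
\begin{proof}
Let $i: U \to V$ and $r: V \to U$ satisfy $r \circ i = {\rm id}$, with $U \subset X$ and $V \subset \A^N_k$ nonempty and open. Put $W = (r \times r)^{-1}(\Omega) \subset \A^{2N}_k$ and consider the morphism $(v,v') \mapsto r(v) * r(v')$ on $W$.

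Let $x \in X^0(F)$. By Lemma \ref{lemma general position}(a), the points $y \in \Omega_x \cap U_F$ with $x*y \in U_F$ form a dense open subset of $X_F$. Its preimage in $V_F$ is nonempty and open, so it contains an $F$-point $v$. Put $y = r(v)$ and $v' = i(x*y)$. Then $(v,v')$ lies in $W(F)$ and maps to $y*(x*y) = x$.
\end{proof}

\section{Construction of rational retractions and consequences}
\label{section retractions}

\subsection{Rational curves over a double cover of a rational variety}

The next proposition replaces a rational curve defined over $F$ by a morphism defined over $k$.

\begin{proposition}
\label{proposition key}
Let $X$ satisfy Hypothesis \ref{hypothesis} and be unirational over $k$. Let $F$ be a separable quadratic extension of a purely transcendental extension $F_0 = k(\tau_1, \ldots, \tau_d)$ of $k$, where $d \geq 1$. Suppose that $x_0, x_1 \in X^0(F)$ are directly $R$-equivalent. Then there are an open subset $W \subset X \times \A^N_k$ for some $N$, a $k$-morphism $s: W \to X$ and a point $v \in F^N$ such that
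\[
(x_0, v) \in W(F) \quad \text{and} \quad s(x_0, v) = x_1.
\]
\end{proposition}
\begin{proof}
Fix a dominant $k$-morphism $\varphi: D \to X$, with $D$ open in $\A^m_k$, and a rational map $h: \A^1_F \dashrightarrow X_F$ with $h(0)=x_0$ and $h(1) = x_1$. Put $r = m+1$. Let $G \subset \A^r_F$ be the open set of pairs $(t,u)$ at which $h(t)$, $\varphi(u)$ and their product are defined, and set
\[
g: G \to X_F, \qquad g(t,u) = h(t) * \varphi(u).
\]
Let $\sigma$ be the nontrivial automorphism of $F/F_0$. Applying $\sigma$ to coefficients gives an open set ${}^\sigma G \subset \A^r_F$ and a morphism ${}^\sigma g: {}^\sigma G \to X_F$. Since $\varphi$ and the composition law are defined over $k$, we have ${}^\sigma g(t,u) = {}^\sigma h(t) * \varphi(u)$.

\smallskip
\noindent \emph{Step 1: a morphism defined over $k$.} Choose $\alpha \in F \setminus F_0$. As $\sigma(\alpha) \neq \alpha$, the formulas
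\[
w = a + \alpha \, b, \qquad w' = a + \sigma(\alpha) \, b
\]
define a linear change of coordinates from $(a,b)$ to $(w,w')$ on $\A^r_F \times \A^r_F$. Let $B \subset \A^{2r}_F$ be the open set given by the conditions $w \in G$, $w' \in {}^\sigma G$ and $(g(w), {}^\sigma g(w')) \in \Omega$. Define
\[
\nu: B \to X_F, \qquad \nu(a,b) = g(a + \alpha \, b) * {}^\sigma g(a + \sigma(\alpha)\, b).
\]
In the coordinates $(a,b)$, applying $\sigma$ to coefficients interchanges the two factors of this product. Both $\Omega$ and $*$ are symmetric, so $B$ and $\nu$ are fixed by $\sigma$. By Galois descent, they come from an open subset $B_0 \subset \A^{2r}_{F_0}$ and a morphism $B_0 \to X_{F_0}$.

Now $\A^{2r}_{F_0}$ is the generic fiber of the projection $\A^{d+2r}_k \to \A^d_k$. Since $X$ is of finite type over $k$, the composite $B_0 \to X_{F_0} \to X$ extends to a $k$-morphism
\[
\rho: V \to X
\]
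on an open subset $V \subset \A^{d+2r}_k$ containing $B_0$. Through the maps $B \to B_0 \to V$, every $F$-point of $B$ gives an $F$-point of $V$. Hence
\begin{equation}
\label{equation image}
g(w) * {}^\sigma g(w') \in \rho(V(F))
\end{equation}
for all $w \in G(F)$ and $w' \in {}^\sigma G(F)$ for which the product is defined. We emphasize that $w'$ need not be the conjugate of $w$.

\smallskip
\noindent \emph{Step 2: choice of points.} The field $F$ is infinite and $\varphi_F$ is dominant. By Lemma \ref{lemma general position}(a), we may therefore choose $u \in D(F)$ with $\varphi(u) \in \Omega_{x_0} \cap \Omega_{x_1}$. For $j = 0,1$, put
\[
y_j = x_j * \varphi(u) = g(j,u) \in X^0(F).
\]
The point ${}^\sigma h(0) = \sigma(x_0)$ is smooth. So, by the same lemma, the rational map
\[
u' \mapsto {}^\sigma g(0,u') = \sigma(x_0) * \varphi(u')
\]
from $\A^m_F$ to $X_F$ is dominant. Choose $u' \in D(F)$ such that $z := {}^\sigma g(0,u')$ is defined and lies in the dense open set $\Omega_{y_0} \cap \Omega_{y_1}$. We apply \eqref{equation image} with $w = (j,u)$ and $w' = (0,u')$, and obtain $v_0, v_1 \in V(F)$ with
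\[
\rho(v_0) = y_0 * z, \qquad \rho(v_1) = y_1 * z.
\]

\smallskip
\noindent \emph{Step 3: the formula.} By \eqref{equation law}, the following products are defined and have the indicated values:
\[
x_0 * \varphi(u) = y_0, \quad y_0 * \rho(v_0) = z, \quad z * \rho(v_1) = y_1, \quad y_1 * \varphi(u) = x_1.
\]
Let $W$ be the open subset of $X \times D \times V \times V$ on which the four successive products in
\[
s(x, \xi, \xi_0, \xi_1) := \Bigl(\bigl((x * \varphi(\xi)) * \rho(\xi_0)\bigr) * \rho(\xi_1)\Bigr) * \varphi(\xi)
\]
are defined. Then $s: W \to X$ is a $k$-morphism, the point $(x_0,u,v_0,v_1)$ lies in $W(F)$, and its image is $x_1$.
\end{proof}

Applied to $F = k(X)$, this yields the main result of the section.

\begin{theorem}
\label{theorem relative}
Let $X$ satisfy Hypothesis \ref{hypothesis}. Assume that $X$ is not a cone and that $X^0(k)$ is nonempty. Let $f: Y \to X^0$ be a morphism of varieties over $k$. If $\eta_X$ is $R$-equivalent on $X^0$ to $f(y)$ for some $y \in Y(k(X))$, then $X$ is a rational retract of $Y \times \A^N_k$ for some $N$.
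\end{theorem}
\begin{proof}
Write $K = k(X)$. By Theorem \ref{theorem Kollar} and Lemma \ref{lemma general position}(b), Proposition \ref{proposition key} applies with $F = K$. Choose points
\[
f(y) = x_0, \ x_1, \ \ldots, \ x_e = \eta_X
\]
of $X^0(K)$ such that consecutive ones are directly $R$-equivalent. For $1 \leq j \leq e$, the proposition provides a $k$-morphism $s_j$ from an open subset of $X \times \A^{N_j}_k$ to $X$ and a point $v_j \in K^{N_j}$ with $s_j(x_{j-1}, v_j) = x_j$. Put $N = N_1 + \cdots + N_e$. The expression
\[
(y', \xi_1, \ldots, \xi_e) \mapsto s_e\bigl( \cdots s_2(s_1(f(y'), \xi_1), \xi_2) \cdots, \xi_e\bigr)
\]
defines a $k$-morphism on an open subset of $Y \times \A^N_k$. This subset contains the $K$-point $(y, v_1, \ldots, v_e)$, which is sent to $\eta_X$. We conclude by Lemma \ref{lemma retract}.
\end{proof}

\subsection{\texorpdfstring{$\A^1$}{A1}-weakly equivalent cubics}

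An $\A^1$-weak equivalence between two varieties need not be represented by a morphism of schemes. Nevertheless, Theorem \ref{theorem relative} gives it a birational meaning in the case of cubics.

\begin{corollary}
\label{corollary weak equivalence}
Let $X$ and $X'$ be smooth cubic hypersurfaces of dimension at least $2$ over $k$, each having a $k$-point. If there is an epimorphism of sheaves $\theta: \pi_0^{\A^1}(X') \to \pi_0^{\A^1}(X)$, then $X$ is a rational retract of $X' \times \A^N_k$ for some $N$. This holds in particular if $X$ and $X'$ are $\A^1$-weakly equivalent.
\end{corollary}
\begin{proof}
The class $\theta[\eta_{X'}]$ is represented by a morphism $f: Y \to X$, where $Y$ is a dense open subset of $X'$. The sections $[f]$ and $\theta[Y \hookrightarrow X']$ of $\pi_0^{\A^1}(X)$ have the same generic stalk, so they become equal after we shrink $Y$. Writing $K = k(X)$, we then have $\theta[y] = [f(y)]$ for every $y \in Y(K)$.

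Since $\theta$ is an epimorphism, there is $x' \in X'(K)$ with $\theta[x'] = [\eta_X]$. We move $x'$ into $Y$ as follows. By Theorem \ref{theorem Kollar}, there is a dominant morphism $\varphi: D \to X'$ with $D$ open in an affine space. Choose $u \in D(K)$ such that $z = x' * \varphi(u)$ is defined. The rational map $\xi \mapsto z * \varphi(\xi)$ sends $u$ to $x'$, and it is dominant by Lemma \ref{lemma general position}(a). It therefore sends some $K$-point of its domain to a point $y \in Y(K)$, which is $R$-equivalent to $x'$.

Thus $[f(y)] = [\eta_X]$. By Theorem \ref{theorem AM}, the points $f(y)$ and $\eta_X$ are $R$-equivalent, and Theorem \ref{theorem relative} applies.
\end{proof}

\section{Characterization of retract rational cubic hypersurfaces and applications}
\label{section characterization}

\subsection{\texorpdfstring{$\A^1$}{A1}-connected cubic hypersurfaces}

We begin with smooth cubics, for which no assumption on the base field is needed.

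\begin{theorem}
\label{theorem smooth}
For a smooth cubic hypersurface $X$ of dimension at least $2$ over a field $k$, the following are equivalent:
\begin{itemize}
\item[(1)] $X$ is $\A^1$-connected;
\item[(2)] $X$ is retract rational;
\item[(3)] there is a morphism $W \to X$, with $W$ open in an affine space over $k$, that is surjective on $F$-points for every infinite field $F \supset k$;
\item[(4)] $X(F)/R$ is a singleton for every field extension $F/k$;
\item[(5)] $\eta_X$ is $R$-equivalent over $k(X)$ to a point of $X(k)$.
\end{itemize}
\end{theorem}
\begin{proof}
$(1) \Rightarrow (5)$: By Theorem \ref{theorem AM}, both $X(k)/R$ and $X(k(X))/R$ are singletons.

$(5) \Rightarrow (2)$: Apply Theorem \ref{theorem relative} with $Y = \Spec k$.

$(2) \Rightarrow (3)$: This is Lemma \ref{lemma surjective}.

$(3) \Rightarrow (4)$: The open set $W$ is nonempty, since $X$ has points over an algebraic closure of $k$. If $F$ is infinite, then $W(F)$ is nonempty and any two of its points are $R$-equivalent, so the same is true of $X(F)$. If $F$ is finite, Proposition \ref{proposition specialization R} for the ring $F[t]_{(t)}$ gives a map $X(F(t))/R \to X(F)/R$. Its source is a singleton by the previous case. It is surjective, because it fixes the classes of constant points.

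$(4) \Rightarrow (1)$: This is part of Theorem \ref{theorem AM}.
\end{proof}

On a singular cubic, a chain of rational curves may pass through singular points, where the composition law is undefined. However, a rational double point makes the cubic rational, and this lets us choose a different chain.

\begin{theorem}
\label{theorem singular}
Let $k$ be a field of characteristic $0$. Let $Y$ be a smooth proper variety over $k$ that is stably birational to a geometrically integral cubic hypersurface. Then $Y$ is $\A^1$-connected if and only if it is retract rational.
\end{theorem}
\begin{proof}
In characteristic $0$, every retract rational smooth proper variety is $\A^1$-connected \cite[Theorem 2.3.6]{AM}. Conversely, assume that $Y$ is $\A^1$-connected, and let $X$ be the given cubic, with equation $C=0$. Retract rationality is a stable birational invariant \cite[\S 3]{Saltman}, so it is enough to prove it for $X$.

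The points of multiplicity $3$ on $X$ form the linear subspace of those $[v]$ with $\sum_i v_i \, \partial_i C = 0$, which is defined over $k$. If this subspace is nonempty, then $X$ is a cone and is stably birational to a geometrically integral cubic of smaller dimension. We may therefore assume that it is empty. Then every singular point of $X$, over any extension $F$ of $k$, has multiplicity $2$. Projection from a singular $F$-point shows that $X_F$ is rational. In particular, we are done if $X$ has a singular $k$-point, and we assume that it has none.

Let $\widetilde X \to X$ be a resolution of singularities and put $K = k(X)$. The set of $R$-equivalence classes is a birational invariant of smooth proper varieties in characteristic $0$ \cite[Proposition 10]{CTS}, and it is unchanged by taking the product with a projective space. By Theorem \ref{theorem AM} for $Y$, the sets $\widetilde X(k)/R$ and $\widetilde X(K)/R$ are singletons. Hence $X$ has a $k$-point $p$, which is smooth by our assumption, and $\eta_X$ is $R$-equivalent to $p$ on $X$.

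This forces $\dim X \geq 2$. Indeed, a singular geometrically integral plane cubic has exactly one singular point, which is then $k$-rational, while on a smooth plane cubic $R$-equivalent points are equal. So $X$ satisfies Hypothesis \ref{hypothesis}.

We claim that $\eta_X$ and $p$ are $R$-equivalent on $X^0$. If $X$ has no singular $K$-point, then all the $K$-points in a chain joining them on $X$ are smooth, and the claim follows. If $X$ has a singular $K$-point, then $X_K$ is rational. By Lemma \ref{lemma surjective} over the base field $K$, any two points of $X^0(K)$ are then directly $R$-equivalent on $X^0$. This proves the claim, and Theorem \ref{theorem relative} with $f = p: \Spec k \to X^0$ finishes the proof.
\end{proof}

\subsection{Specialization of retract rationality}

A retraction on the generic fiber of a family may degenerate on the special fiber. By Theorem \ref{theorem smooth}, we can specialize $R$-equivalences instead.

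\begin{theorem}
\label{theorem specialization}
Let $A$ be a discrete valuation ring with fraction field $L$ and residue field $\kappa$. Let $\sX \subset \P^{n+1}_A$, with $n \geq 2$, be a cubic hypersurface that is smooth over $A$. If $\sX_L$ is retract rational over $L$, then $\sX_\kappa$ is retract rational over $\kappa$. The same implication holds for the geometric fibers.
\end{theorem}
\begin{proof}
Put $X = \sX_\kappa$ and $K = \kappa(X)$. By Theorem \ref{theorem smooth}, the set $\sX(L')/R$ is a singleton for every extension $L'/L$. In particular, $\sX(L)$ is nonempty, and so is $X(\kappa)$ by properness.

Let $A'$ be the henselization of the local ring of $\sX$ at the generic point of $X$. This is a discrete valuation ring over $A$ with residue field $K$. If $L'$ is its fraction field, then Proposition \ref{proposition specialization R} gives a surjection $\sX(L')/R \to X(K)/R$. Hence $X(K)/R$ is a singleton. So $X$ satisfies condition (5) of Theorem \ref{theorem smooth}, and is retract rational.

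If the geometric generic fiber is retract rational, then so is $\sX_{L_1}$ for some finite extension $L_1/L$. By the Krull--Akizuki theorem, $A$ is dominated by a discrete valuation ring with fraction field $L_1$ and with residue field finite over $\kappa$. The first part, applied over this ring, proves the last assertion.
\end{proof}

\begin{corollary}
\label{corollary locus}
Let $S$ be a scheme and let $\sX \subset \P^{n+1}_S$, with $n \geq 2$, be a smooth family of cubic hypersurfaces. The points of $S$ over which the geometric fiber is retract rational form a countable union of closed subsets.
\end{corollary}
\begin{proof}
Retract rationality is insensitive to an extension of algebraically closed fields $E \subset E'$. Indeed, a retraction over $E'$ is defined over a finitely generated $E$-subalgebra, and can be restricted to a general closed point of its spectrum. It therefore suffices to treat the universal family over the scheme $H$ of smooth cubics in $\P^{n+1}_{\mathbb Z}$.

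Since $H$ is noetherian, any specialization between two of its points is induced by a morphism from the spectrum of a discrete valuation ring. By Theorem \ref{theorem specialization}, the locus in question is stable under specialization. It is thus the union of the closures of its points. Finally, $H$ is of finite type over $\mathbb Z$, and so has only countably many points.
\end{proof}

\begin{remark}
The proof of Proposition \ref{proposition key} needs the composition law to be symmetric under the Galois group of $F/F_0$, and so does not extend to arbitrary varieties. We do not know whether every $\A^1$-connected smooth proper variety is retract rational. Nor do we know whether the conditions of Theorem \ref{theorem smooth} follow from universal ${\rm CH}_0$-triviality of the cubic.
\end{remark}

\end{document}
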